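\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\declaretheorem[numberlike=equation]{theorem}
\declaretheorem[numberlike=equation]{lemma}
\declaretheorem[numberlike=equation]{corollary}
\declaretheorem[numberlike=equation]{question}
\declaretheorem[numberlike=equation]{hypothesis}
\declaretheorem[numberlike=equation,style=definition]{definition}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\VBP}{\mathsf{VBP}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Hardness of Equations for $\VP$}
\author{Claude}
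\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algebraic natural proof against a class of polynomials is a nonzero, efficiently computable polynomial that vanishes on the coefficient vectors of the class. Chatterjee, Kumar, Ramya, Saptharishi and Tengse showed that $\VNP$ has no such equations if the Permanent is exponentially hard, and left the case of $\VP$ open. We give barriers for $\VP$ itself, under cryptographic hypotheses.
\begin{itemize}
\item A constant-free natural proof against $\VP$, or even against algebraic branching programs, yields polynomial-size circuits that decode random binary quasi-abelian codes of rate $1/2$ and length $L$ from $(\log L)^C$ errors, for arbitrarily large constants $C$. Under GRH, a natural proof with arbitrary complex constants breaks a version of Ring-LPN.
\item Suppose that there are subexponentially secure pseudorandom functions in $\NC^1$. Then univariate polynomials of degree less than $N$ with circuits of size $\poly(\log N)$ have no constant-free equations of size and degree $\poly(N)$. The same is true of polynomials of degree $n$ in $\log n/\log\log n$ variables with circuits of size $\poly(n)$. Under GRH, arbitrary constants are allowed here too.
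\end{itemize}
The first set of results comes from iterating a generator inside a ring of truncated power series, where the degree cannot grow. The second comes from Newton interpolation on a sequence of shrinking blocks.
\end{abstract}

\section{Introduction}

No super-polynomial lower bound is known for general algebraic circuits computing an explicit family of polynomials. The lower bounds that we have for restricted circuits mostly follow one pattern: build a matrix from the coefficients of a polynomial, and show that its rank is small whenever the polynomial is easy. Before investing further in this pattern, one would like to know whether it can reach general circuits at all.

For Boolean circuits, Razborov and Rudich~\cite{RR97} answered the corresponding question. A property of truth tables that is easy to test, holds for many functions and fails for all small circuits would break every candidate pseudorandom function. This paper proves statements of that kind for algebraic circuits.

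\subsection{Algebraically natural proofs}

We use the framework of Forbes, Shpilka and Volk~\cite{FSV18} and Grochow, Kumar, Saks and Saraf~\cite{GKSS17}, with the quantifiers as in~\cite{CKRST}. Let $d=d(n)\ge1$ be polynomially bounded, and let $N=\binom{n+d}{n}$. We identify an $n$-variate polynomial of degree at most $d$ with its vector of $N$ coefficients. An \emph{equation} for a set of such polynomials is a nonzero $N$-variate polynomial that vanishes on the set.

\begin{definition}[Natural proofs]
A family $\{P_N\}\in\VP$ is a \emph{natural proof against $\VP_d$} if, for every polynomial $s$ and all large $n$, $P_N$ is an equation for the $n$-variate polynomials of degree at most $d$ with circuits of size $s(n)$ over $\C$. It is \emph{constant-free} if $\{P_N\}\in\VP^0$. Natural proofs against $\VBP_d$ are defined in the same way, with algebraic branching programs (ABPs) in place of circuits.
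\end{definition}

The class $\VP^0$ is recalled in Section~\ref{sec:prelim}. It contains the minors of matrices whose entries are linear forms with integer coefficients of polynomial bit-length, so it covers the usual rank arguments. A natural proof against $\VP_d$ is also one against $\VBP_d$. The central question of the framework is the following.

\begin{question}\label{q:main}
Are there natural proofs against $\VP_d$ for every polynomially bounded $d$?
\end{question}

Chatterjee, Kumar, Ramya, Saptharishi and Tengse~\cite{CKRST} gave evidence in both directions. They constructed efficient equations for the polynomials in $\VP$, and in $\VNP$, that have small integer coefficients. They also showed that the whole of $\VNP$ has no natural proofs if the Permanent needs circuits of size $2^{m^{\varepsilon}}$ (see also~\cite{KRST22}). They posed the extension of this barrier to $\VP$ as an open problem.

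\subsection{Our results}

\subsubsection*{Natural proofs give decoders}

Fix a prime $p$, for instance $p=2$. Let $m=m(n)\ge8$ be a polynomially bounded power of $p$, and put
\[
G=(\Z/m)^{n+1},\qquad r=n^2,\qquad L=2r|G|,\qquad t=\lfloor m/8\rfloor .
\]
A matrix $A\in\F_p[G]^{r\times 2r}$ over the group algebra is the parity-check matrix of a \emph{quasi-abelian code} of length $L$ and design rate $1/2$. In the problem $\mathsf{Dec}_{p,m}$, the matrix $A$ is uniformly random and $e\in\F_p[G]^{2r}\cong\F_p^L$ is a uniformly random vector of Hamming weight $t$. The task is to recover $e$ from $(A,Ae)$.

\begin{restatable}[Natural proofs give decoders]{theorem}{ThmDec}\label{thm:dec}
Suppose that there is a constant-free natural proof against $\VBP_d$. Then for every prime $p$ and every $m$ as above with $m>d$, Boolean circuits of size $\poly(L)$ solve $\mathsf{Dec}_{p,m}$ with probability $1-2^{-\Omega(n)}$.
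\end{restatable}

Information set decoding~\cite{Pra62} takes about $2^t\poly(L)$ steps on this problem. If $m\approx n^C$, the decoder in Theorem~\ref{thm:dec} has size $2^{O(n\log n)}=2^{t^{1/C+o(1)}}$, and $C$ can be any large constant. So the following is a subexponential hardness assumption about decoding.

\begin{hypothesis}\label{hyp:dec}
For some prime $p$ and some $m>n$ as above, no circuits of size $\poly(L)$ solve $\mathsf{Dec}_{p,m}$ with probability at least $1/2$ for all large $n$.
\end{hypothesis}

\begin{corollary}[Conditional hardness of equations for $\VP$]\label{cor:vp}
Under Hypothesis~\ref{hyp:dec}, there is no constant-free natural proof against $\VBP_d$ or $\VP_d$ for any $d<m$, and in particular for $d=n$.
\end{corollary}

To allow arbitrary complex constants in the equation, we have to give up the choice of the prime. Let
\[
R_n=\Z[x_1,\dots,x_n]/(x_1,\dots,x_n)^{d+1},\qquad y^v=\prod_i(1+x_i)^{v_i}.
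\]
Write $R_n(K)$ for the same ring with coefficients in $K$. An element of $R_n$ is \emph{$(t,m)$-sparse} if it equals $\sum_{l=1}^t\gamma_l\,y^{v_l}$ with $\gamma_l\in\Z$ and $v_l\in\{0,\dots,m-1\}^n$. The Ring-LPN problem with sparse secrets, over $R_n(\F_p)$, asks to distinguish $(a_1,\dots,a_c,\sum_i a_is_i)$ from a uniform tuple, where the $a_i$ are uniform and the $s_i$ are sparse.

\begin{restatable}[Arbitrary constants]{theorem}{ThmRing}\label{thm:ring}
Assume GRH, and suppose that there is a natural proof against $\VBP_d$. Let $c,t,m\ge1$ be polynomially bounded. Then for all large $n$ there are a prime $p$ with $\poly(N)$ bits and a Boolean circuit of size $\poly(N)$ on $R_n(\F_p)^{c+1}$ with the following properties.
\begin{itemize}
\item It accepts every tuple $(a_1,\dots,a_c,\sum_i a_is_i)$ in which the $s_i$ are $(t,m)$-sparse.
\item It rejects at least half of all tuples.
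\end{itemize}
\end{restatable}

Thus, if GRH holds and this Ring-LPN problem is hard modulo all such primes for some $d,c,t,m$, then the answer to Question~\ref{q:main} is no.

\subsubsection*{Barriers from pseudorandom functions}

Our second set of results uses a generic assumption. It follows, for example, from the subexponential hardness of factoring Blum integers or of the decisional Diffie--Hellman problem~\cite{NR04}.

\begin{hypothesis}[Subexponentially secure PRFs in $\NC^1$]\label{hyp:prf}
There are constants $0<\delta\le1\le C_1$ such that the following holds for all large $\lambda$. Some distribution on functions $h:\{0,1\}^\lambda\to\{0,1\}$, each having a De Morgan formula with at most $\lambda^{C_1}$ leaves, cannot be distinguished from a uniformly random function with advantage $1/2$ by oracle circuits of size $2^{\lambda^\delta}$.
\end{hypothesis}

\begin{restatable}[Succinct hitting sets from PRFs]{theorem}{ThmPRF}\label{thm:prf}
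Under Hypothesis~\ref{hyp:prf}, there is a constant $C$ such that the following holds for all large $S$ and all $k\ge1$, $D\ge2$ with $D^k\le S$. Let $P$ be a nonzero polynomial in $D^k$ variables, of degree at most $S$, with a constant-free circuit of size $S$. Then $P(F)\neq0$ for some $F\in\C[x_1,\dots,x_k]$ of individual degree less than $D$ that has a circuit of size $(\log S)^{Ck}$. Under GRH, the circuit for $P$ may use arbitrary complex constants.
\end{restatable}

\begin{restatable}{corollary}{CorPRF}\label{cor:prf}
Under Hypothesis~\ref{hyp:prf}, there is a constant $C'$ such that none of the following sets has equations in $\VP^0$, or in $\VP$ if GRH holds. In each case $N$ is the number of coefficients.
\begin{enumerate}
\item Univariate polynomials of degree less than $N$ with circuits of size $(\log N)^{C'}$.
\item Polynomials of degree at most $n$ in $\lfloor\log n/\log\log n\rfloor$ variables with circuits of size $n^{C'}$. Here $N=n^{\Theta(\log n/\log\log n)}$.
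\item For any integer $c\ge2$, polynomials of degree at most $n^c$ in $n$ variables with circuits of size $N^{C'/c}$.
\end{enumerate}
\end{restatable}

\subsection{Discussion and relations to prior work}

The closest earlier result is the barrier for $\VNP$ in~\cite{CKRST,KRST22}. Our conclusions are about the smaller classes $\VP$ and $\VBP$. They therefore address the use of equations to prove $\VP\ne\VNP$, on which a barrier for $\VNP$ is silent. They also show, conditionally, that the bound on the coefficients in the equations of~\cite{CKRST} cannot be dropped for $\VP$.

The price is a different kind of hypothesis. We do not derive any of our results from the hardness of the Permanent. Theorems~\ref{thm:dec} and~\ref{thm:ring} reach polynomial size in exactly the setting of Question~\ref{q:main}, but they concern structured decoding problems. Theorem~\ref{thm:prf} uses a standard assumption, but it reaches polynomial size only when the number of variables is small.

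\paragraph{On the decoding hypothesis.}
Quasi-abelian syndrome decoding was proposed as a cryptographic assumption by Bombar, Couteau, Couvreur and Ducros~\cite{BCCD23}, generalizing the Ring-LPN assumption of~\cite{BCGIKS20}. Their applications use group algebras that split into fields, and some of those parameters have been attacked through sparse interpolation~\cite{BDHV25}. Our group is a $p$-group, so its algebra over $\F_p$ is a local ring. This case, like the ring in Theorem~\ref{thm:ring}, has had much less cryptanalysis. We know no attack that refutes Hypothesis~\ref{hyp:dec}, and no reduction to it from unstructured LPN. Theorem~\ref{thm:dec} itself is an unconditional implication.

\paragraph{Relations to prior work.}
Aaronson and Drucker~\cite{AD08} asked for pseudorandom polynomials with small circuits. Forbes, Shpilka and Volk~\cite{FSV18} constructed succinct hitting sets for restricted classes of equations. Bl\"aser, Ikenmeyer, Jindal and Lysikov~\cite{BIJL18} showed, conditionally, that certain varieties cannot be cut out by easy equations, whereas a barrier needs every equation to be hard. Chatterjee and Tengse~\cite{CT23} derived lower bounds from $\VP$-succinct hitting sets and asked which assumptions give such objects. Raz~\cite{Raz26} recently studied natural proofs of super-linear lower bounds for linear maps over finite fields. To our knowledge, no barrier to super-polynomial lower bounds for general algebraic circuits had been derived from a Boolean hardness assumption.

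Several of our tools are borrowed. Iterating a generator goes back to Goldreich, Goldwasser and Micali~\cite{GGM86}. Using an LPN-type assumption recursively, so that its public randomness is itself pseudorandom, is the idea behind trapdoored matrices~\cite{VZ25,BN25}. Lemma~\ref{lem:const} adapts the search-to-decision reductions for learning with errors~\cite{Reg09,ACPS09}. Turning a natural proof into an algorithm is in the spirit of~\cite{CIKK16}. The removal of complex constants follows B\"urgisser~\cite{Bur00}.

\subsection{Proof ideas}

\subsubsection*{Decoders from equations}

A random polynomial in $j$ variables can be assembled from $d+1$ random polynomials in $j-1$ variables. So it suffices to stretch $c$ random polynomials to $c(d+1)$ pseudorandom ones, and to repeat this $n$ times. For the final circuit to be small, each round must add to the size rather than multiply it. The usual obstacle is that each round increases the degree.

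We avoid the obstacle by working in $R_n$, since discarding the terms of degree above $d$ is cheap and can be done once at the end. The map $a\mapsto\sum_ia_is_i$ with sparse $s_i$ is linear over $R_n$, so the $n$ rounds form a product of $n$ small matrices, which is an ABP. An equation for ABPs must therefore detect the structure in some round. The link to codes is the identity $(1+x)^m=1+x^m$ in characteristic $p$, which makes $R_n(\F_p)$ a quotient of the group algebra of $(\Z/m)^n$.

\subsubsection*{Hitting sets from pseudorandom functions}

Arithmetizing a pseudorandom function in $\NC^1$ gives a polynomial with pseudorandom values on a grid. As noted in~\cite{AD08,FSV18}, this is not enough: the degree is much larger than the side of the grid, and we do not control the remaining coefficients. We use this construction for only a small block of the available degrees at a time. The uncontrolled part then falls into later blocks, where later choices compensate for it. The blocks shrink geometrically, so polylogarithmically many suffice for each variable.

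\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:stretch} turns an equation for ABPs into an equation for Ring-LPN samples and proves Theorem~\ref{thm:ring}. Sections~\ref{sec:dec} and~\ref{sec:prf} prove Theorems~\ref{thm:dec} and~\ref{thm:prf}. We end with open questions in Section~\ref{sec:open}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and basics}

\begin{itemize}
\item Logarithms are to base $2$. The \emph{weight} of an integer polynomial is the sum of the absolute values of its coefficients. We write $\ip{a}{s}=\sum_ia_is_i$ and $\zeta_M=e^{2\pi i/M}$.
\item Circuits have fan-in two. A circuit is \emph{constant-free} if its only constants are $0,\pm1$. The \emph{formal degree} is $1$ at a leaf, the maximum over the children at a sum gate, and their sum at a product gate. The class $\VP^0$~\cite{Mal03} consists of the families with constant-free circuits of polynomial size and formal degree.
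\item By induction on the gates, a constant-free circuit of size $S$ and formal degree $\Delta$ computes a polynomial of weight at most $2^{S\Delta}$. We always have $\Delta\le2^S$.
\item Discarding all terms of degree above $d$ multiplies the size of a circuit or an ABP by at most $O(d^2)$, by the standard homogenization.
\end{itemize}

\begin{lemma}[Polynomial identity lemma]\label{lem:sz}
A nonzero polynomial of degree at most $\Delta$ over a field vanishes on at most a $\Delta/|X|$ fraction of any finite grid $X\times\dots\times X$.
\end{lemma}

\subsection{Simulating equations by Boolean circuits}

B\"urgisser~\cite[Theorem 4.1]{Bur00} proved the following under GRH. Consider a system of integer polynomial equations in $\nu$ unknowns, of degree at most $\Delta\ge\nu$ and weight at most $w$. If it is solvable over $\C$, then it is solvable modulo at least $\pi(x)/\Delta^{O(\nu)}-\sqrt{x}\log(wx)$ primes $p\le x$, where $\pi$ counts primes. Taking $x=2^{O(W^2)}$ gives the form that we use.

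\begin{lemma}[\cite{Bur00}]\label{lem:grh}
Assume GRH. Suppose that a system of integer polynomial equations in at most $W$ unknowns, of degree at most $2^W$ and weight at most $2^{2^W}$, is solvable over $\C$. Then it is solvable modulo a prime $p$ with $2^W<p<2^{O(W^2)}$.
\end{lemma}

\begin{lemma}[Zero tests]\label{lem:zero}
Let $T$ have at most $W$ variables and a circuit of size $W$ over $\C$. Suppose that either
\begin{enumerate}
\item for some $M\le W$, each constant in the circuit can be obtained from $1$ and $\zeta_M$ by $W$ field operations, or
\item GRH holds.
\end{enumerate}
Then a Boolean circuit of size $W^{O(1)}$ decides whether $T(z)\ne0$, for $0/1$ inputs $z$.
\end{lemma}

\begin{proof}
In the first case, keep numerators and denominators separately. This computes a nonzero constant multiple of $T$ from $\pm1$ and $\zeta_M$ without division. Represent elements of $\Z[\zeta_M]$ by their at most $M$ integer coordinates. We obtain a constant-free circuit of size $W^{O(1)}$ whose outputs all vanish exactly when $T(z)=0$. The product of all its nonzero output values, over all $0/1$ inputs, has $2^{W^{O(1)}}$ bits. Some prime with $W^{O(1)}$ bits does not divide this product, and we evaluate the circuit modulo that prime.

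In the second case, replace the constants by unknowns $\theta$, obtaining $T_\theta$. Let $X$ be the set of $0/1$ zeros of $T$. Consider the equations $T_\theta(z)=0$ for $z\in X$, together with $u\prod_{z\notin X}T_\theta(z)=1$, where $u$ is one more unknown. This system is solvable over $\C$. It has degree $2^{O(W)}$ and weight $2^{2^{O(W)}}$. Lemma~\ref{lem:grh} gives a solution modulo a prime with $W^{O(1)}$ bits. Evaluating $T_\theta$ at that solution, modulo the prime, decides membership in $X$.
\end{proof}

\section{From equations for ABPs to equations for Ring-LPN}\label{sec:stretch}

Define $R_j$ and its sparse elements for $0\le j\le n$ just as for $R_n$, with the same $d$. Thus $R_0=\Z$, and $R_{j-1}$ is a subring of $R_j$. We use the coefficients of the monomials of degree at most $d$ as coordinates. A vector is sparse if all its entries are.

\subsection{The stretching lemma}

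\begin{lemma}\label{lem:stretch}
There is an absolute constant $C_0$ with the following property. Let $n\ge2$, let $d,c,t,m\ge1$, and put $\sigma=(ndctm)^{C_0}$. Let $P$ be an equation of degree $\Delta$ for the $n$-variate polynomials of degree at most $d$ that have ABPs of size $\sigma$.

Then there is an affine map $\Lambda:R_n(\C)^c\times R_n(\C)\to R_n(\C)$, with integer coefficients of $\poly(\sigma,\log\Delta)$ bits, such that $Q=P\circ\Lambda$ is nonzero and
\begin{equation}\label{eq:vanish}
Q(a,\ip{a}{s})=0\qquad\text{for all }a\in R_n(\C)^c\text{ and all $(t,m)$-sparse }s\in R_n^c .
\end{equation}
\end{lemma}

\begin{proof}
We try to construct nonzero polynomials $P_j$ on $R_j(\C)^c$, of degree at most $\Delta$, for $j=n,n-1,\dots,0$. Start with $P_n(u)=P(u_1)$. Given $P_j$, consider
\begin{equation}\label{eq:pack}
P_j\Bigl(u+\sum_{k=1}^d x_j^k\,w_k\Bigr),\qquad u,w_1,\dots,w_d\in R_{j-1}(\C)^c .
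\end{equation}
The argument of $P_j$ is a linear function of $(u,w_1,\dots,w_d)$. It is surjective, as one sees by expanding an element of $R_j(\C)^c$ in powers of $x_j$. So \eqref{eq:pack} is a nonzero polynomial.

Go through the $cd$ ring elements $w_{k,i}$ one at a time. If there is a sparse $s\in R_{j-1}^c$ such that substituting $w_{k,i}=\ip{u}{s}$ leaves the current polynomial nonzero, make that substitution. Otherwise, \emph{stop}. With the exponents in $s$ fixed, the result of a substitution has degree at most $\Delta$ in the coefficients $\gamma_l$. By Lemma~\ref{lem:sz}, we may therefore always choose these coefficients in $\{0,\dots,\Delta\}$.

If all $cd$ substitutions succeed, we obtain the nonzero polynomial
\[
P_{j-1}(u)=P_j(M_ju),\qquad M_j=I+\sum_{k=1}^dx_j^k\,S_{j,k},
\]
where each $S_{j,k}$ is a $c\times c$ matrix with sparse entries.

\paragraph{The process must stop.}
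Suppose it does not. Choose $u\in\C^c$ with $P_0(u)\ne0$, and let $f$ be the first entry of $M_n\cdots M_1u$, computed in $R_n(\C)$. Then $P(f)\ne0$.

Each entry of each $M_j$ is represented by a sum of at most $dt+1$ products of at most $nm+d+1$ affine forms. Multiply these matrices in $\C[x_1,\dots,x_n]$, and discard the terms of degree above $d$ at the end. This gives an ABP for $f$ of size $\poly(n,d,c,t,m)$, which is at most $\sigma$ for a suitable $C_0$. But then $P(f)=0$, a contradiction.

\paragraph{The equation.}
When the process stops, at some level $j$, we have a nonzero polynomial $Q'(u,w,w')$. Here $w$ is the current ring element and $w'$ stands for the unprocessed ones. For every sparse $s\in R_{j-1}^c$, the polynomial $Q'(u,\ip{u}{s},w')$ is identically zero. Fix the coordinates of $w'$ to values in $\{0,\dots,\Delta\}$ that keep $Q'$ nonzero.

Let $\rho:R_n\to R_{j-1}$ set $x_j,\dots,x_n$ to zero. It is a surjective ring homomorphism and takes sparse elements to sparse elements. Hence $Q(a,b)=Q'(\rho(a),\rho(b),w')$ is nonzero and satisfies~\eqref{eq:vanish}.

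All substitutions were affine with integer coefficients, so $Q=P\circ\Lambda$ for such a map $\Lambda$. The entries of the matrices involved have weight at most $1+dt\Delta2^{nm}$. At most $n$ of these matrices are composed, and $\log N\le n\log(d+1)$. The bound on the bit-length follows.
\end{proof}

\subsection{Equations with arbitrary constants}

\ThmRing*

\begin{proof}
The quantity $\sigma$ is polynomial in $n$, so Lemma~\ref{lem:stretch} applies to $P_N$ for all large $n$. It gives a nonzero $Q$ of degree at most $\Delta=\poly(N)$, with a circuit of size $\poly(N)$. Choose a point $z$ with coordinates in $\{0,\dots,\Delta\}$ and $Q(z)\ne0$.

Replace the constants of the circuit by unknowns $\theta$, and impose the following equations on $\theta$ and one more unknown $u$.
\begin{itemize}
\item $u\,Q_\theta(z)=1$.
\item Every monomial in $(a,b)$ of degree above $\Delta$ has coefficient zero in $Q_\theta$.
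\item For every choice of the exponents of a sparse $s$, all coefficients of $Q_\theta(a,\ip{a}{s})$ are zero, when it is viewed as a polynomial in $a$ and the coefficients $\gamma_l$ of $s$.
\end{itemize}
The original constants give a solution. For the last item this follows from~\eqref{eq:vanish}, since a polynomial that vanishes at all integer points is zero.

The system meets the bounds of Lemma~\ref{lem:grh} for some $W=\poly(N)$ with $2^W\ge2\Delta$. So it has a solution modulo a prime $p>2\Delta$ with $\poly(N)$ bits. Our Boolean circuit evaluates $Q_\theta$ at this solution over $\F_p$, and accepts if the value is zero. The last item gives the first required property. The other two items and Lemma~\ref{lem:sz} give the second.
\end{proof}

\section{Decoding with a natural proof}\label{sec:dec}

The polynomial $Q$ recognizes Ring-LPN samples. We first use it to read off a little information about the secret, and then amplify this to a decoder.

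\subsection{Reading off constant terms}

\begin{lemma}\label{lem:const}
Let $q$ be a power of the prime $p$. Let $\bar Q$ be a nonzero polynomial over $\F_q$, of degree at most $\Delta$, in the coordinates of $R_n(\F_q)^{c+1}$. There is a randomized algorithm that makes $cpN$ evaluations of $\bar Q$ and $\poly(c,p,N)$ further field operations, with the following guarantee.

Let $s\in R_n(\F_p)^c$ be such that $\bar Q(a,\ip{a}{s})$ is the zero polynomial in $a$. Given $(a,\ip{a}{s})$ for a uniform $a\in R_n(\F_q)^c$, the algorithm outputs the constant terms $s_1(0),\dots,s_c(0)$ with probability at least $1-cp\Delta/q$.
\end{lemma}

\begin{proof}
List the monomials as $\mu_1,\dots,\mu_N$ in order of non-increasing degree. Let $I_j$ be the $\F_q$-span of the first $j$ of them. Multiplying $\mu_j$ by an element with no constant term gives an element of $I_{j-1}$.

Let $Q_j(a,w)=\bar Q(a,\ip{a}{s}+w)$, with $w$ ranging over $I_j$. As formal polynomials, $Q_0=0$ and $Q_N\ne0$. Let $J$ be the least index with $Q_J\ne0$.

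On input $(a,b)$, the algorithm runs a test for each $j\le N$, each $i\le c$ and each guess $g\in\F_p$. It draws uniform $\rho\in\F_q$ and $w\in I_{j-1}$. It forms $a'$ by adding $\rho\mu_j$ to $a_i$, puts $b'=b+g\rho\mu_j+w$, and evaluates $\bar Q(a',b')$. Since $b=\ip{a}{s}$,
\[
b'-\ip{a'}{s}=(g-s_i(0))\,\rho\mu_j+\tilde w,\qquad \tilde w=w-\rho\mu_j\,(s_i-s_i(0))\in I_{j-1}.
\]
The map $(a,\rho,w)\mapsto(a',\rho,\tilde w)$ is a bijection, so the latter triple is uniform. There are three cases with $j\le J$.
\begin{itemize}
\item If $j<J$, the test returns a value of $Q_j$, which is zero.
\item If $j=J$ and $g=s_i(0)$, it returns a value of $Q_{J-1}$, which is zero.
\item If $j=J$ and $g\ne s_i(0)$, it returns the value of $Q_J$ at a uniform point. This is nonzero with probability at least $1-\Delta/q$.
\end{itemize}
The algorithm finds the least $j$ for which some test is nonzero. For each $i$, it outputs the guess whose test at that $j$ is zero. It is correct whenever all the tests of the third kind are nonzero, and there are fewer than $cp$ of them.
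\end{proof}

\subsection{Putting it all together}

\ThmDec*

\begin{proof}
Put $c=2rm$ and $q=p^r$. For large $n$, apply Lemma~\ref{lem:stretch} to $P_N$ with these $c,t,m$, obtaining $Q$. Note that $N\le(d+1)^n\le|G|=2^{O(n\log n)}$, and that $Q$ has degree $\Delta=\poly(N)$.

\paragraph{Reducing the equation modulo $p$.}
Since $\{P_N\}\in\VP^0$, the polynomial $Q$ has integer coefficients and weight $2^{\poly(N)}$. It also has a circuit of size $\poly(N)$ with integer constants. Let $p^\nu$ be the largest power of $p$ that divides all its coefficients, so that $\nu\le\poly(N)$. Define $\bar Q=(Q/p^\nu)\bmod p$, which is nonzero.

For each sparse $s$, equation~\eqref{eq:vanish} is an identity of integer polynomials in $a$. Hence it also holds for $\bar Q$. To evaluate $\bar Q$ over $\F_q=\F_p[X]/(\phi)$, lift the monic polynomial $\phi$ and the inputs to $\Z[X]$. Run the circuit for $Q$ in $(\Z/p^{\nu+1})[X]/(\phi)$, and divide the coordinates of the result by $p^\nu$. This takes a Boolean circuit of size $\poly(N)$.

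\paragraph{Summing the error over cosets.}
Let $\omega_1,\dots,\omega_r$ be a basis of $\F_q$ over $\F_p$. Combine the rows of $A$, and the entries of $Ae$, with these coefficients. We get a uniform $\alpha\in\F_q[G]^{2r}$ together with $\beta=\ip{\alpha}{e}$.

Let $\varphi:G\to\Z/m$ be a surjective homomorphism. As $m$ is a prime power, $\varphi$ maps some standard generator to a unit. Its kernel $H$ is therefore isomorphic to $(\Z/m)^n$. Choose $g$ with $\varphi(g)=1$. In multiplicative notation, write
\[
e_i=\sum_{l\in\Z/m}e_{i,l}\,g^l,\qquad \alpha_i=\sum_{l\in\Z/m}\alpha_{i,l}\,g^{-l},\qquad e_{i,l},\,\alpha_{i,l}\in\F_q[H].
\]
The part of $\beta$ supported on $H$ is $\sum_{i,l}\alpha_{i,l}e_{i,l}$. The $c$ elements $\alpha_{i,l}$ are independent and uniform.

Send the $n$ generators of $H$ to $1+x_1,\dots,1+x_n$. Because $m>d$, we have $(1+x_j)^m=1+x_j^m=1$ in $R_n(\F_q)$. So this defines a surjective $\F_q$-algebra homomorphism $\psi:\F_q[H]\to R_n(\F_q)$. Applying $\psi$ gives a pair $(a,\ip{a}{s})$ with $a$ uniform and $s=(\psi(e_{i,l}))_{i,l}$. Each entry of $s$ is the reduction of a $(t,m)$-sparse element.

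Lemma~\ref{lem:const} now recovers the constant term of each $\psi(e_{i,l})$. This term is the sum of the coefficients of $e_i$ on the coset $\varphi^{-1}(l)$. We do this for every surjective $\varphi$. There are at most $|G|$ of them, so the probability of any failure is at most $|G|\,cp\Delta/p^{n^2}=2^{-\Omega(n^2)}$.

\paragraph{Recovering the error.}
Return to additive notation, and let $e_i(z)$ be the coefficient of $z\in G$ in $e_i$. Call $e$ \emph{separated} if no two points in the support of the same $e_i$ are congruent modulo $pG$. A random $e$ fails to be separated with probability at most $t^2p^{-(n+1)}$. Assume that it is separated.

For each homomorphism $\varphi:G\to\Z/m$, define
\[
e_i^\varphi(z)=\sum_{z':\,\varphi(z')=\varphi(z)}e_i(z')
\]
if $\varphi$ is surjective, and $e_i^\varphi(z)=0$ otherwise. We have computed all these values. A uniform $\varphi$ fails to be surjective with probability $p^{-(n+1)}$. It sends a given nonzero element to $0$ with probability at most $1/2$, and with probability exactly $1/m$ if that element is outside $pG$.
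\begin{itemize}
\item Suppose $e_i(z)\ne0$. No other point of the support is congruent to $z$. So $e_i^\varphi(z)=e_i(z)$ with probability at least $1-t/m-p^{-(n+1)}>3/4$.
\item Suppose $e_i(z)=0$. At most one point of the support is congruent to $z$. So $e_i^\varphi(z)\ne0$ with probability at most $1/2+t/m\le5/8$.
\end{itemize}
Thus $e_i(z)$ is the nonzero value taken by more than $3/4$ of the $e_i^\varphi(z)$ if there is such a value, and is zero otherwise.

The whole procedure has size $\poly(L)$ and fails with probability $2^{-\Omega(n)}$. By averaging, we can fix its internal randomness.
\end{proof}

Corollary~\ref{cor:vp} follows at once. The proof used only that $P_N$ vanishes on ABPs of size $\sigma$, a polynomial in $n$ that does not depend on the size or degree of $P_N$.

\section{Succinct hitting sets from pseudorandom functions}\label{sec:prf}

Fix $S,k,D$ as in Theorem~\ref{thm:prf}. Put $\lambda=\lceil(\log S)^{2/\delta}\rceil$ and $K=\lceil\lambda^{C_1}\rceil$. The functions $h$ of Hypothesis~\ref{hyp:prf} are then secure against circuits of size $S^{\log S}$.

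Replace $u\wedge v$ by $uv$, $u\vee v$ by $u+v-uv$, and $\neg u$ by $1-u$ in the formula for $h$. This gives a polynomial $\hat h$ that agrees with $h$ on $\{0,1\}^\lambda$. It has degree at most $K$ and a circuit of size $O(K)$.

\subsection{Shrinking blocks}

A \emph{primorial} is the product of the first $i$ primes, for some $i\ge0$. Set $D_1=D$. While $D_j>0$, let $m_j$ be the largest primorial that is at most $\lceil D_j/K\rceil$, and put $D_{j+1}=D_j-m_j$. Let $B$ be the number of steps. Then $B\le D$, $\sum_jm_j=D$, and
\begin{equation}\label{eq:slack}
K(m_j-1)<D_j .
\end{equation}

Each $m_j$ has at most $\log D$ prime factors, so the next prime is at most $(\log D+2)^2$. By maximality, $m_j>D_j/(K(\log D+2)^2)$. The $D_j$ therefore decrease geometrically, and
\begin{equation}\label{eq:blocks}
B\le K(\log D+2)^3=(\log S)^{O(1)} .
\end{equation}

Define
\[
V_j(x)=x^{m_j}-j^{m_j},\qquad Z_j(x)=\prod_{j'<j}V_{j'}(x),
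\]
and let $H_j$ be the set of the $m_j$ roots of $V_j$. Note that $\deg Z_j=D-D_j$. Primorials are useful because they let us compute a Boolean name for a point of $H_j$ in low degree.

\begin{lemma}\label{lem:enc}
There is a vector $\enc_j(x)$ of at most $2\log D$ polynomials that maps $H_j$ injectively to $0/1$ strings. Its entries have degree less than $m_j$ and circuits of size $\poly(\log D)$.
\end{lemma}

\begin{proof}
Write a point of $H_j$ as $x=j\zeta_{m_j}^z$. For a prime $\pi$ dividing $m_j$, we have $(x/j)^{m_j/\pi}=\zeta_\pi^z$. By interpolation, each of the $\lceil\log\pi\rceil$ bits of $z\bmod\pi$ is a polynomial of degree less than $\pi$ in $(x/j)^{m_j/\pi}$. Its degree in $x$ is less than $m_j$, and repeated squaring computes it in size $O(\pi+\log D)$. These residues determine $z$ modulo $m_j$ by the Chinese Remainder Theorem. The number of bits is at most $2\log m_j$.
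\end{proof}

\subsection{A triangular decomposition}

Let $\U$ be the space of $k$-variate polynomials of individual degree less than $D$. For $J=(j_1,\dots,j_k)\in\{1,\dots,B\}^k$, define
\[
H_J=H_{j_1}\times\dots\times H_{j_k},\qquad Z_J=\prod_iZ_{j_i}(x_i),\qquad
\U_J=Z_J\cdot\{\Phi:\deg_{x_i}\Phi<m_{j_i}\text{ for all }i\}.
\]
Let $E_J:\C^{H_J}\to\U_J$ be the linear isomorphism that interpolates the given values on $H_J$ and multiplies the result by $Z_J$. Order the indices $J$ lexicographically, and let $\U_{>J}$ be the sum of the spaces $\U_{J'}$ with $J'>J$.

\begin{lemma}\label{lem:tri}
We have $\U=\bigoplus_J\U_J$. Moreover, if $\deg_{x_i}\Phi<D_{j_i}$ for all $i$, then
\[
Z_J\Phi\in E_J(\Phi|_{H_J})+\U_{>J}.
\]
\end{lemma}

\begin{proof}
Let $k=1$. Division by $V_j$ gives
\[
\{\deg<D_j\}=\{\deg<m_j\}\oplus V_j\cdot\{\deg<D_{j+1}\},
\]
and the first component of a polynomial is its interpolant on $H_j$. Multiplying by $Z_j$ and iterating, we get $Z_j\cdot\{\deg<D_j\}=\bigoplus_{j'\ge j}\U_{j'}$. The component of $Z_j\Phi$ in $\U_j$ is $E_j(\Phi|_{H_j})$. The case $j=1$ gives the decomposition of $\U$.

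For general $k$, take the tensor product of these decompositions. Every component of $Z_J\Phi$ other than the one in $\U_J$ has an index $J'\ne J$ that is at least $J$ in each coordinate. Such an index is lexicographically later.
\end{proof}

\subsection{Putting it all together}

\ThmPRF*

\begin{proof}
Let $\ell=\lceil\log(2S)\rceil$. For an index $J$ and a function $h$ in the support of the pseudorandom distribution, define
\[
\Phi_{J,h}=\sum_{b=0}^{\ell-1}2^b\,\hat h\bigl(\enc_{j_1}(x_1),\dots,\enc_{j_k}(x_k),\operatorname{bin}(b),0,\dots,0\bigr),
\]
where $\operatorname{bin}(b)$ is $b$ written with $\lceil\log\ell\rceil$ bits. The arguments fit, since $2k\log D+\lceil\log\ell\rceil\le\lambda$ for large $S$. We will choose functions $h_J$ so that
\[
F=\sum_JZ_J\,\Phi_{J,h_J}
\]
has the required properties.

\paragraph{Succinctness.}
By~\eqref{eq:slack}, the degree of $\Phi_{J,h}$ in $x_i$ is less than $D_{j_i}$. Hence $F\in\U$, and Lemma~\ref{lem:tri} applies to each summand. Each summand has a circuit of size $(\log S)^{O(1)}$, and there are $B^k$ summands. By~\eqref{eq:blocks}, $F$ has size $(\log S)^{O(k)}$.

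\paragraph{The hitting property.}
We choose the $h_J$ in lexicographic order. Let $F_{<J}$ be the sum of the terms chosen before step $J$. We maintain the invariant that
\begin{equation}\label{eq:inv}
P\text{ is not identically zero on }F_{<J}+\U_J+\U_{>J}.
\end{equation}
It holds initially because $P\ne0$.

Assume~\eqref{eq:inv}. By Lemma~\ref{lem:sz}, there is a $w=\sum_{J'>J}E_{J'}(z_{J'})$, with all entries of the $z_{J'}$ in $\{0,\dots,S\}$, such that
\[
T(z)=P\bigl(F_{<J}+E_J(z)+w\bigr)
\]
is a nonzero polynomial in $z\in\C^{H_J}$. Its degree is at most $S$.

Consider the following test of an oracle $h$. For each $\xi\in H_J$ and $0\le b<\ell$, query $h$ on the string that encodes $(\xi,b)$ as in the definition of $\Phi_{J,h}$. Use the answer as bit $b$ of an integer $z_\xi$. Accept if $T(z)\ne0$. The queries are distinct by Lemma~\ref{lem:enc}. So for a uniformly random function, $z$ is uniform in $\{0,\dots,2^\ell-1\}^{H_J}$, and the test accepts with probability at least $1-S/2^\ell\ge1/2$.

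We claim that the test has a Boolean circuit of size $S^{O(1)}$, with an absolute constant in the exponent. The polynomial $T$, viewed as a function of the bits of $z$, has a circuit of size $S^{O(1)}$. Its constants are those of $P$, powers of two, and the coefficients of $F_{<J}$, $E_J$ and $w$. Under GRH, the claim follows from Lemma~\ref{lem:zero}.

If instead $P$ is constant-free, let $M=\max_jm_j\le D$. Every $m_j$ divides $M$, since they are all primorials. The constants in Lemma~\ref{lem:enc} and the points of the $H_j$ are thus obtained from $1$ and $\zeta_M$ by $S^{O(1)}$ field operations. The same is then true of the coefficients of $E_J$ and $w$, by interpolation. It is also true of the coefficients of $F_{<J}$, by evaluating its at most $B^k\le S$ summands on a grid of $D^k$ points and interpolating. So the first case of Lemma~\ref{lem:zero} applies.

For large $S$, the size of the test is below $S^{\log S}$. If it rejected every $h$ in the support of the pseudorandom distribution, it would have advantage at least $1/2$. Hence it accepts some such function, which we take as $h_J$. For this function, $z=\Phi_{J,h_J}|_{H_J}$. By Lemma~\ref{lem:tri}, the point
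\[
F_{<J}+E_J(z)+w\quad\text{lies in}\quad F_{<J}+Z_J\Phi_{J,h_J}+\U_{>J},
\]
and $P$ is nonzero at this point. This is~\eqref{eq:inv} for the next index. At the last index we have $\U_{>J}=0$, and so $P(F)\ne0$.
\end{proof}

\CorPRF*

\begin{proof}
For the first item, apply Theorem~\ref{thm:prf} with $k=1$, $D=N$ and $S=N^{\lceil\log N\rceil}$.

For the other two, let $d$ be the bound on the total degree, and take $D=d+1$. View a candidate equation as a polynomial in all $D^k$ coefficients that ignores those of total degree above $d$. Theorem~\ref{thm:prf} gives an $F$ on which it is nonzero. We then discard the terms of $F$ of degree above $d$, at the cost of a factor $O(d^2)$ in size.

In the second item, take $S=2^{\lceil\log n\rceil^3}$, so that $(\log S)^{Ck}=n^{O(1)}$. In the third, take $k=n$ and $S=2^{n^2}$. Since $N\ge(d/n)^n\ge n^{cn/2}$, the size is $n^{2Cn}\cdot O(d^2)\le N^{(4C+1)/c}$ for large $n$. In all three cases, $S$ eventually exceeds $D^k$ and every fixed polynomial in $N$.
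\end{proof}

\section{Open questions}\label{sec:open}

\begin{description}
\item[The full barrier from a generic assumption.] Theorem~\ref{thm:prf} loses a polylogarithmic factor for each variable. Removing this loss would give the conclusion of Corollary~\ref{cor:vp} for circuits from Hypothesis~\ref{hyp:prf}. A barrier for $\VP$ from the hardness of the Permanent alone, as asked in~\cite{CKRST}, also remains open.

\item[Decoding over local group algebras.] By Theorem~\ref{thm:dec}, a super-polynomial lower bound for ABPs by a constant-free natural proof must bring with it a new decoding algorithm. Is there such an algorithm, or can Hypothesis~\ref{hyp:dec} be derived from the hardness of unstructured LPN?

\item[Formulas.] Lemma~\ref{lem:stretch} multiplies $n$ matrices, which by the usual recursion gives formulas of size $n^{O(\log n)}$. Is there a similar barrier for formulas of polynomial size?
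\end{description}

\end{document}
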